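\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\fg}{\mathfrak{g}}
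\newcommand{\rR}{\mathrm{R}}
\newcommand{\Qb}{\overline{\bQ}}
\newcommand{\Ql}{\overline{\bQ}_{\ell}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}

\title{Constructing abelian schemes from their fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a geometrically irreducible $\ell$-adic local system on a variety over a number field comes from an abelian scheme if and only if its fibres come from abelian varieties of bounded dimension and subexponential height. The rank is arbitrary and no bad reduction is required. As a result, for local systems of abelian type with traces in a number field, a weak form of Szpiro's conjecture reduces the relative Fontaine--Mazur conjecture to the case of a point. In rank two, over totally real fields of odd degree and under standard hypotheses, the height bound is the only conjectural input.
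\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be a smooth, geometrically connected, quasi-projective variety of dimension $d\ge1$ over a number field $K$. Call a lisse $\Ql$-sheaf on $U$ \emph{abelian} if it is a direct summand of $\rR^1f_*\Ql$ for an abelian scheme $f\colon\cA\to U$. We use the same word for Galois representations, viewed as sheaves on a point. Write $h(x)$ for the logarithmic Weil height in a projective embedding of $U$, and $h(A)$ for the stable Faltings height. An abelian sheaf $L$ has three properties.
\begin{enumerate}
\item[(a)] It extends to a lisse sheaf on a model of $U$ over some $\cO_K[1/N]$.
\item[(b)] There is an integer $g$ such that, for every closed point $x$, the fibre $L_x$ is a summand of $H^1(A_x)$ for an abelian variety $A_x/K(x)$ of dimension at most $g$.
\item[(c)] The $A_x$ can be chosen so that, for all $n$ and $\epsilon>0$, we have $h(A_x)\ll_{n,\epsilon}\exp(\epsilon h(x))$ on points of degree at most $n$.
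\end{enumerate}
The fibres of an abelian scheme in fact satisfy $h(A_x)\ll1+h(x)$, which is exponentially stronger than (c). Conditions (b) and (c) require no relation between the $A_x$ for different $x$. We show that they force a family to exist all the same.

\begin{theorem}\label{main}
A geometrically irreducible lisse $\Ql$-sheaf on $U$ that satisfies \textup{(a)--(c)} is abelian.
\end{theorem}

A sparse set of fibres already suffices. Let $\varphi$ be a dominant morphism of $\bQ$-schemes from a dense open subset of $U$ to $\bA^d_{\bQ}$, and let $n$ be its degree. Say that $t\in\bZ^d$ is \emph{$(g,h)$-abelian} if, for some closed point $x$ above $t$, the fibre $L_x$ is a summand of $H^1(A)$ for an abelian variety $A/K(x)$ with $\dim A\le g$ and $h(A)\le h$.

\begin{theorem}\label{quant}
There is $\epsilon=\epsilon(d,g,n)>0$ with the following property. If $L$ is geometrically irreducible, satisfies \textup{(a)}, and is not abelian, then only $O(X^{d-\epsilon})$ points of $[1,X]^d\cap\bZ^d$ are $(g,X^\epsilon)$-abelian.
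\end{theorem}

For the applications, consider the following bound for abelian varieties $A$ of dimension at most $g$ over number fields $F$ of degree at most $n$:
\begin{equation}\tag{Sz}
h(A)\ll_{g,n,\delta}\bigl(|\Delta_F|\,N_A\bigr)^{\delta}.
\end{equation}
Here $\Delta_F$ is the discriminant and $N_A$ is the norm of the conductor. The generalized Szpiro conjecture (see \cite{Hin}) predicts a bound linear in $\log(|\Delta_F|N_A)$, and hence (Sz) for every $\delta>0$.

\begin{corollary}\label{corsz}
Let $L$ be geometrically irreducible and satisfy \textup{(a)}, with all Frobenius traces in one number field. There are $g$, $n$ and $\delta>0$, depending on $(U,L)$, such that \textup{(Sz)} for these parameters implies the following: if every irreducible fibre $L_x$ is abelian, then $L$ is abelian.
\end{corollary}

In rank two, potential modularity supplies enough abelian fibres.

\begin{corollary}\label{cortwo}
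Let $K$ be totally real of odd degree, and let $U$ be open in a smooth projective curve $C$ with $C(K)\ne\emptyset$; the case $U=C$ is allowed. Let $L$ have rank two and satisfy \textup{(a)}, with determinant $\Ql(-1)$ and Frobenius traces in one number field. Assume that its fibres are de Rham with Hodge--Tate weights $\{0,1\}$, that $\ell\ge7$, and that its residual representation is geometrically absolutely irreducible. There are $g$, $n$ and $\delta>0$ such that, if \textup{(Sz)} holds for abelian varieties of $\GL_2$-type over totally real fields, then $L$ is abelian.
\end{corollary}

\begin{remark}
The relative Fontaine--Mazur conjecture \cite{LZ,Pet} predicts that a geometrically irreducible lisse sheaf on $U$ comes from geometry, up to a twist. Snowden and Tsimerman \cite{ST} proved this on curves for rank two sheaves with cyclotomic determinant, rational traces and infinite monodromy at a cusp. Krishnamoorthy, Yang and Zuo \cite{KYZ} allowed traces in any number field. Both proofs apply a theorem of Drinfeld modulo $p$, and that theorem is the reason for the rank and the cusp. We take our abelian varieties from the closed points of $U$ instead, so neither restriction appears. Condition (a) is known to be automatic; see the introduction of \cite{KYZ}.
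\end{remark}

\begin{remark}
Patrikis, Voloch and Zarhin \cite[Theorem 3.1]{PVZ} show that the Hodge, Tate, Fontaine--Mazur and semisimplicity conjectures make every absolutely irreducible, de Rham, compatible system of $\bQ_\ell$-representations with the Hodge numbers of an abelian variety abelian. Given (Sz), Corollary~\ref{corsz} carries this from a point to a base of any dimension.
\end{remark}

\begin{remark}
Theorems~\ref{main} and~\ref{quant} are unconditional. The corollaries are not, so we do not remove the cusp hypothesis of \cite{ST,KYZ} unconditionally. For $\GL_2$-type over $\bQ$, the bound (Sz) is known with a large exponent \cite{vK}, whereas we need a small one.
\end{remark}

\begin{question}
Does Theorem~\ref{main} hold without (c)?
\end{question}

\subsection{Summary of the proof}

Suppose that many points $t$ are $(g,X^\epsilon)$-abelian.
\begin{itemize}
\item We record each $t$, together with the moduli point of its abelian variety, as a rational point of a fixed variety $T$. This variety carries the sheaf $\cL=\varphi_*L$ and the cohomology $V$ of an abelian scheme. At our points, the Frobenius eigenvalues of $\cL$ occur in $V$, up to roots of unity.
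\item Let $W\subset T$ be a subvariety dominating $\bA^d$. If the monodromy of $\cL$ on $W$ is linked to that of $V$, in a sense defined by weights, then Hodge theory shows that $L$ is abelian.
\item Otherwise, Deligne's theorem shows that this coincidence of eigenvalues is rare in $W(\bF_p)$. The saving is a power of $p$, uniformly in $W$.
\item Points of small height that occupy few residue classes lie on a hypersurface of small degree. We can therefore cut $W$ down and repeat. We end on a subvariety of small degree that does not dominate $\bA^d$, and it holds too few points.
\end{itemize}
The interpolation in the last step is Walsh's \cite{Wal}. The idea of using monodromy to confine rational points to subvarieties, by induction on dimension, comes from Ellenberg, Lawrence and Venkatesh \cite{ELV}. They use \'etale covers where we use Frobenius eigenvalues. The passage from complex variations of Hodge structure to abelian schemes is Simpson's \cite{Sim}.

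\subsection{Outline}

Section~\ref{s:bg} collects standard facts. Section~\ref{s:hodge} treats linked monodromy and \S\ref{s:count} treats unlinked monodromy. The parameter spaces and the interpolation lemma are in \S\ref{s:param}. We prove the theorems in \S\ref{s:proof} and the corollaries in \S\ref{s:cor}.

\section{Background}\label{s:bg}

Fix an embedding $K\subset\bC$ and an isomorphism $\Ql\cong\bC$. Purity refers to this isomorphism, and $\Fr$ denotes geometric Frobenius. A monodromy group is the Zariski closure of the image of a geometric fundamental group.

\subsection{Abelian varieties}

\begin{lemma}\label{av}
Let $A$ be an abelian variety over a number field and let $\rho$ be an irreducible constituent of $H^1(A)$, of dimension $r$.
\begin{enumerate}
\item[(i)] For each $\sigma\in\Gal(\Qb/\bQ)$, some constituent of $H^1(A)$ has as its Frobenius traces the $\sigma$-conjugates of those of $\rho$.
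\item[(ii)] Suppose that $A$ is simple and that the traces of $\rho$ lie in a number field $E$. Then $2\dim A\le r^2[E:\bQ]$, and $A$ has good reduction at every $v\nmid\ell$ where $\rho$ is unramified.
\end{enumerate}
\end{lemma}

\begin{proof}
By Faltings \cite{Fal}, $H^1(A)$ is semisimple and its constituents are cut out by the primitive idempotents of $\End(A)\otimes\Qb$. Since $\tr(a\Fr_v)\in\bQ$ for $a\in\End(A)$, conjugating the idempotent conjugates the traces. This proves (i).

For (ii), let $Z$ be the centre of the division algebra $D=\End(A)\otimes\bQ$, with $[D:Z]=m^2$. Then $H^1(A)=\bigoplus_\tau\rho_\tau^{\oplus m}$, indexed by the embeddings of $Z$. The $\rho_\tau$ are pairwise non-isomorphic and are all conjugates of $\rho$, so $[Z:\bQ]\le[E:\bQ]$. The Betti cohomology is a $D$-vector space of dimension $mr[Z:\bQ]$ over $\bQ$, so $m\le r$. This gives the dimension bound.

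The inertia invariants of $V_\ell(A)$ at $v$ form the Tate module of the special fibre of the N\'eron model, on which $Z$ has rational traces. So all the $\tau$-components of this space have the same dimension. If one $\rho_\tau$ is unramified, then all are.
\end{proof}

\subsection{Sizes of varieties}

The \emph{size} of a polynomial over $\bQ$ is the maximum of $2$, its degree, and the logarithmic height of its vector of coefficients. The size of a $\bQ$-irreducible closed subvariety $W\subset\bA^M$ is the maximum of $2$, its degree, and its height in the sense of \cite{KPS}. We need only crude forms of the arithmetic B\'ezout and projection inequalities \cite[\S\S1--2]{KPS}. In the following statements, all inputs have size at most $B$, and the exponents depend only on $M$.
\begin{enumerate}
\item[(S1)] If $f$ does not vanish on $W$, then $W\cap\{f=0\}$ has at most $B^2$ components, each of size $B^{O(1)}$.
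\item[(S2)] If a linear map sends $W$ onto a hypersurface, then the primitive integral equation of that hypersurface has size $B^{O(1)}$.
\item[(S3)] Discriminants and primitive factors of polynomials have size $B^{O(1)}$.
\end{enumerate}

\subsection{Specialization and purity}

The next lemma follows from Abhyankar's lemma and specialization of the tame fundamental group \cite[XIII]{SGA}.

\begin{lemma}\label{spec}
Let $S$ be connected and regular, and flat of finite type over $\bZ[1/\ell]$. Let $Z$ be a finite \'etale cover of $\bP^1_S\setminus D$, where $D$ is finite \'etale over $S$, and take a lisse sheaf on $Z$. On every geometric fibre, the cover and the sheaf are tame. If one geometric fibre of $Z$ is connected then all are, and the monodromy groups on the fibres are all conjugate.
\end{lemma}

From now on $L$ is geometrically irreducible and satisfies (a). Choose a nonzero $Q\in\bZ[t_1,\dots,t_d]$ such that $\varphi$ is finite \'etale over $U_0=\{Q\neq0\}$, and put $\cL=\varphi_*L$ on $U_0$. Choose a multiple $N$ of $\ell$ such that this cover and $\cL$ extend over $\cU_0=\Spec\bZ[t,1/NQ]$. We will enlarge $N$ finitely many times.

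\begin{lemma}\label{pure}
If some fibre of $L$ is abelian then, for suitable $N$, the sheaf $\cL$ is pointwise pure of weight one on $\cU_0$.
\end{lemma}

\begin{proof}
By the Lefschetz theorem, $L$ stays geometrically irreducible on the preimage of a general line of $\bA^d_K$. By Lemma~\ref{spec}, its reduction at almost every place of $K$ is irreducible. An irreducible lisse sheaf on a smooth variety over a finite field is pure \cite{Laf,Del12}. The reduction of the abelian fibre shows that the weight is one.
\end{proof}

\section{Abelian schemes from linked monodromy}\label{s:hodge}

Let $G\subset\GL_r\times\GL_m$ be connected and semisimple. Let $G_1$ be the product of the simple factors of $G$ that act nontrivially on $\bC^r$. We say that $G$ is \emph{linked} if every weight of $G_1$ on $\bC^r$ is also a weight of $G_1$ on $\bC^m$.

\begin{proposition}\label{hodge}
Let $W$ be a smooth connected complex variety with a dominant map to $U_{0,\bC}$, and let $V$ be the first cohomology of an abelian scheme over $W$. Suppose that the identity component of the monodromy group of $\cL\oplus V$ on $W$ is semisimple and linked. If some fibre $L_{x_0}$ is abelian, then $L$ is abelian.
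\end{proposition}

Call a complex local system \emph{admissible} if its monodromy eigenvalues are algebraic integers and each of its $\Aut(\bC)$-conjugates underlies a polarizable complex variation of Hodge structure with types in $\{(1,0),(0,1)\}$. Admissibility is preserved by pullback and by finite \'etale pushforward. It passes to direct summands by \cite[1.13]{Del87}.

\begin{lemma}\label{adm}
Under the hypotheses of Proposition~\ref{hodge}, $L$ is admissible on a dense open subset of $U_\bC$.
\end{lemma}

\begin{proof}
After passing to a finite \'etale cover of $W$, the monodromy group $G$ is connected. Since $G$ is linked, every simple factor acts nontrivially on $V$. So the map from $G$ to the monodromy group $G_V$ of $V$ is an isogeny. Hence a power of each monodromy eigenvalue on $\cL$ is a monomial in eigenvalues on $V$, and these are algebraic units.

As $V$ is defined over $\bQ$, conjugating $\cL$ by $\Aut(\bC)$ keeps the monodromy linked. To prove that $\cL$ is admissible on $W$, it therefore suffices to construct the variation on $\cL$ itself.

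The Lie algebra $\fg$ of $G$ defines a subvariation of $\End(V)$ \cite{And}. At $w\in W$, the Hodge grading of $\fg$ is a derivation. It thus equals $\operatorname{ad}\xi_w$ for a unique semisimple $\xi_w\in\fg$, on which the roots take integer values. On an irreducible representation $R$ of $G$, the eigenvalues of $\xi_w$ are congruent modulo $\bZ$, and its eigenspaces define a polarizable complex variation on the associated local system (see \cite[\S4]{Sim}). Indeed, holomorphy and transversality are conditions on $\xi_w$ alone. The polarization is the hermitian form invariant under $\fg_\bR$, which exists because the Cartan involution $\exp(\pi i\operatorname{ad}\xi_w)$ is inner. It is flat once the monodromy of $V$ lies in $G_V(\bR)^0$, which a further finite cover ensures.

It remains to bound the length of this variation when $R\subset\cL$. Let $\xi_1$ be the component of $\xi_w$ in the Lie algebra of $G_1$. The Hodge grading operator of $V_w$ differs from $\xi_w$ by a semisimple operator commuting with $\fg$. So on each irreducible constituent of $V$, the eigenvalues of $\xi_w$ lie in a set of the form $\{a,a+1\}$. The same is then true of $\xi_1$. Since $\xi_1$ has trace zero on each constituent, its eigenvalues on $V$ lie in the open interval $(-1,1)$. Because $G$ is linked, so do its eigenvalues on $\cL$, where it acts as $\xi_w$. Thus $\xi_w$ has at most two eigenvalues on $R$, and they are consecutive.

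So $\cL$ is admissible on $W$. Restrict to a multisection of $W\to U_{0,\bC}$, pass to a cover that maps to $U_\bC$, shrink, and push forward. The result is admissible and has $L$ as a summand.
\end{proof}

\begin{lemma}\label{simpson}
Let $\Lambda$ be an irreducible admissible local system on a smooth connected complex variety. There are a CM field $E\subset\bC$ and an abelian scheme $f$ with an action of $E$ up to isogeny, such that $\rR^1f_*\bQ\otimes_E\bC\cong\Lambda$.
\end{lemma}

\begin{proof}
This is the construction of \cite[Theorem 5]{Sim}. The traces generate a number field. Every conjugate of $\Lambda$ carries a hermitian form, so $\tr(\gamma^{-1})$ is the complex conjugate of $\tr(\gamma)$ in every embedding. The trace field is therefore totally real or CM. After adjoining roots of unity to split a Brauer class, $\Lambda$ has a model $\Lambda_E$ over a CM field $E$. This model has an invariant skew-hermitian form $\psi$. It has an invariant lattice because the traces are integral.

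Choose a CM type. For $\sigma$ in it, give $\Lambda^\sigma$ its variation and give $\Lambda^{\bar\sigma}$ the conjugate variation. This makes $\Lambda_E$ a rational variation of type $\{(1,0),(0,1)\}$. By irreducibility, each $i\psi^\sigma$ is a real multiple of a polarization. Scale $\psi$ by a totally real element with suitable signs. Then $\tr_{E/\bQ}\psi$ is a polarization, and \cite[4.4.3]{Del71} gives the abelian scheme.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hodge}]
The two lemmas give an abelian scheme $\cA$ with $E$-action over a dense open subset of $U_\bC$. Its local system extends to $U_\bC$, so $\cA$ does too \cite{Gro}. Spreading out and specializing does not change the Betti local system. We may therefore take $\cA$ over $U_{K'}$, for a finite extension $K'/K$ over which $x_0$ is rational. One $E$-eigenspace $L'$ of its cohomology is geometrically isomorphic to $L$. Hence $L\cong L'\otimes\chi$ for a character $\chi$ of $G_{K'}$.

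We now absorb $\chi$. It is a summand of $L_{x_0}\otimes(L'_{x_0})^\vee$, so it is Hodge--Tate, and therefore comes from an algebraic Hecke character \cite[III]{Ser68}. Thus $\chi$ is a realization of a rank one motive $\mathsf M$ for absolute Hodge cycles over $K'$, built from abelian varieties, with coefficients in a finite extension of $E$ \cite[I.4]{Sch}.

Consider the family $\mathsf H=h^1(\cA)\otimes_E\mathsf M$. Its $\ell$-adic realization has $L$ as a summand. At $x_0$, the components of this realization are semisimple, and their traces are the conjugates of those of $L_{x_0}$. By Lemma~\ref{av}(i) and Chebotarev's theorem, they are all abelian. By the de Rham comparison theorem \cite{Bla}, the polarizable variation underlying $\mathsf H$ has type $\{(1,0),(0,1)\}$. It is therefore the first cohomology of an abelian scheme $\cB$ over $U_\bC$.

Define $\cB$ over a finitely generated extension $k$ of $K'$. By Deligne's theorem on absolute Hodge cycles \cite{Del82}, the isomorphism $H^1(\cB_{x_0})\cong\mathsf H_{x_0}$ is $G_k$-equivariant after a finite extension of $k$. It also commutes with geometric monodromy. So $L$ is a summand of the cohomology of $\cB$ over $U_k$.

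Spread $\cB$ out over $U\times S$, where $S$ is smooth with function field $k$, and specialize at a closed point of $S$. This shows that $L$ becomes abelian over a finite extension of $K$. Restriction of scalars then shows that $L$ is abelian.
\end{proof}

\section{Coincidences of Frobenius eigenvalues}\label{s:count}

Fix positive integers $r,m,e$. Call $(\alpha,\beta)\in\GL_r(\bC)\times\GL_m(\bC)$ \emph{matched} if the eigenvalues of $\alpha$ generate a torsion-free group and every eigenvalue of $\alpha^e$ is an eigenvalue of $\beta^e$. Constants in this section depend only on $r,m,e$.

\begin{proposition}\label{count}
There is $\eta\in(0,1)$ with the following property. Let $Z/\bF_p$ be a smooth, geometrically connected affine curve, and put $b=\dim H^1_c(Z_{\overline\bF_p},\Ql)$. Take two tame lisse sheaves on $Z$, of ranks $r$ and $m$, both pure of weight one. Suppose that the monodromy group of their sum has at most $c$ components, and that its identity component is not linked. Then $\Fr_z$ is matched for only $O(c^2(b+1)p^{1-\eta})$ points $z\in Z(\bF_p)$.
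\end{proposition}

The identity component is semisimple by \cite[1.3.9, 3.4.1]{Del80}, so the statement makes sense. For $(\alpha,\beta)$ with eigenvalues $\lambda_i$ and $\mu_j$, put
\[
f(\alpha,\beta)=\frac1{r4^m}\sum_{i=1}^r\prod_{j=1}^m\bigl(2-(\lambda_i/\mu_j)^e-(\mu_j/\lambda_i)^e\bigr).
\]
This is a linear combination of characters. When all eigenvalues have absolute value one, we have $0\le f\le1$. In that case $f=0$ exactly when every $\lambda_i^e$ is some $\mu_j^e$.

\begin{lemma}\label{compact}
There is $\eta_0>0$ with the following property. Let $\sK\subset\mathrm U(r)\times\mathrm U(m)$ be a compact connected semisimple group whose complexification $G$ is not linked. Let $\gamma\in\mathrm U(r)\times\mathrm U(m)$ normalize $\sK$ and induce an inner automorphism of $\sK_1=\sK\cap G_1$. Then for all integers $a\ge1$,
\[
\int_\sK(1-f(\gamma\kappa))^a\,d\kappa\ll a^{-\eta_0}.
\]
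\end{lemma}

\begin{proof}
We first show that $f$ does not vanish identically on $\gamma\sK$. Suppose it does. Choose $\gamma'\in\gamma\sK_1$ centralizing $\sK_1$, and let $\tau$ range over a maximal torus of $\sK_1$. The eigenvalues of $\gamma'\tau$ have the form $a_i\chi_i(\tau)$ on $\bC^r$ and $b_j\psi_j(\tau)$ on $\bC^m$, where $\chi_i$ and $\psi_j$ are the weights of $G_1$. For each $i$, the product $\prod_j(a_i^e\chi_i^e-b_j^e\psi_j^e)$ vanishes on the torus. The torus is connected, so one factor vanishes identically, and then $\chi_i=\psi_j$. Thus $G$ is linked, a contradiction.

There are finitely many $\sK$ up to conjugacy, so we may fix one. The allowed $\gamma$ form a compact set. The functions $\kappa\mapsto f(\gamma\kappa)$ then form a compact set of nonzero elements in a finite-dimensional space of real analytic functions on the connected manifold $\sK$. Their orders of vanishing are bounded. The sublevel set estimate therefore gives $\eta_1>0$ such that
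\[
\operatorname{vol}\{\kappa:f(\gamma\kappa)\le\theta\}\ll\theta^{\eta_1}
\]
uniformly in $\gamma$. The integral is thus $O(\theta^{\eta_1}+\exp(-a\theta))$. Take $\theta=a^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Let $G$ be the identity component, and let $\Pi$ be its preimage in the geometric fundamental group. For $z\in Z(\bF_p)$, the closed subgroup generated by $\Pi$ and $\Fr_z$ defines a tame, geometrically connected cover to which $z$ lifts. At most $c$ such covers occur. Each has degree at most $c$, and so has first Betti number at most $cb$. We may thus assume that the monodromy group is $G$. We may also assume that some $\Fr_{z_0}$ is matched.

Let $\gamma$ be the semisimple part of $p^{-1/2}\Fr_{z_0}$. It normalizes $G$, and its eigenvalues have absolute value one. So it lies in a maximal compact subgroup of the reductive group generated by $G$ and $\gamma$. That subgroup meets $G$ in a maximal compact subgroup $\sK$. After conjugating, $\gamma$ and $\sK$ lie in $\mathrm U(r)\times\mathrm U(m)$.

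The eigenvalues of $p^{1/2}\gamma$ on $\bC^r$ generate a torsion-free group. Hence its image in $\GL_r$ lies in a torus normalizing the image of $G$. A connected group acts on a semisimple group by inner automorphisms. So $\gamma$ induces an inner automorphism of $\sK_1$, and Lemma~\ref{compact} applies.

Write $(1-f)^a=\sum_\rho c_\rho\tr\rho$, summing over irreducible representations of $\GL_r\times\GL_m$. Orthogonality gives $|c_\rho|\le1$. The highest weights that occur are $O(a)$, so the sum of the dimensions is $O(a^{C})$ for a constant $C$. After a half Tate twist, each $\rho$ defines a tame sheaf of weight zero, whose $H^1_c$ has dimension at most $b\dim\rho$. The trace of Frobenius on its $H^2_c$ is
\[
p\tr(\gamma\mid\rho^G)=p\int_\sK\tr\rho(\gamma\kappa)\,d\kappa.
\]
The trace formula and Deligne's bound \cite[3.3.1]{Del80} now give
\[
\sum_{z\in Z(\bF_p)}\bigl(1-f(p^{-1/2}\Fr_z)\bigr)^a\ll pa^{-\eta_0}+b\,a^{C}p^{1/2}.
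\]
Every term on the left is nonnegative, and matched points contribute $1$. Take $a=\lfloor p^{1/(4C)}\rfloor$.
\end{proof}

\section{Parameter spaces and interpolation}\label{s:param}

\begin{lemma}\label{param}
Given $g$ and $n$, there are an integer $e$ and finitely many abelian schemes $\cA\to Y$, with each $Y$ closed in an affine space over $\bQ$, such that the following holds. Let $A$ be a nonzero abelian variety of dimension at most $g$ over a field $F$ of degree at most $n$. Then one of the $Y$ has a rational point $y$ such that:
\begin{enumerate}
\item[(i)] $h(y)\ll_{g,n}\max(1,h(A))$;
\item[(ii)] for every $\gamma\in G_\bQ$, each eigenvalue of $\gamma^e$ on $H^1(\Res_{F/\bQ}A)$ is an eigenvalue of $\gamma^e$ on $H^1(\cA_y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Zarhin's trick, $A'=(A\times A^\vee)^4$ has a principal polarization, and $h(A')=8h(A)$. The field $F(A'[3])$ has degree at most some $n'=n'(g,n)$. Over it, $A'$ defines a point $s$ of the fine moduli scheme with level three structure. Faltings' comparison of heights \cite[\S3]{Fal} gives $h(s)\ll\max(1,h(A))$ in the Baily--Borel embedding. Cover the moduli scheme by finitely many affine open sets, each closed in an affine space, and let $S$ be one that contains $s$. The bound also holds in these affine coordinates.

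Let $\nu=[\bQ(s):\bQ]$. Let $Y$ be the scheme whose $R$-points are pairs consisting of a monic $q\in R[\theta]$ of degree $\nu$ with invertible discriminant, and a point of $S(R[\theta]/(q))$. As coordinates on $Y$ we take the coefficients of $q$, the inverse of its discriminant, and the coefficients of the point in the basis $1,\theta,\dots,\theta^{\nu-1}$. Let $\cA\to Y$ be the Weil restriction of the universal abelian scheme.

Choose a generator $\theta$ of $\bQ(s)$ that is a bounded integral combination of the coordinates of $s$. This gives $y\in Y(\bQ)$, and (i) follows from Cramer's rule. Over the Galois closure of $F(A'[3])$, every conjugate of $A$ is a factor of $\cA_y$. So (ii) holds with $e=n'!$.
\end{proof}

The next lemma is a variant of \cite[Theorem 1.3]{Wal} in which the usable primes may depend on the point. The proof is Walsh's.

\begin{lemma}\label{walsh}
Fix $k\ge1$ and $\kappa,c\in(0,1)$. Let $S$ be a nonempty finite set, and let $\pi\colon S\to\bQ^k$ have values of logarithmic height at most $B\ge1$. Let $\cP$ be a set of at least $cP/\log P$ primes in $[P,2P]$. For $p\in\cP$, let $\Omega_p\subset\bF_p^k$ have at most $P^{k-\kappa}$ elements. Suppose that each $\pi(s)$ is $p$-integral and reduces into $\Omega_p$ for at least $c|\cP|$ primes $p\in\cP$.

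If $P\ge B^{2k/\kappa}$ and $P$ is large in terms of $k,\kappa,c$, then some nonzero integral polynomial of size at most $P$ vanishes at $\pi(s)$ for at least half of the $s\in S$.
\end{lemma}

\begin{proof}
Put $R=\lceil4P^{k-\kappa}/c\rceil$, and choose $s_0,\dots,s_R\in S$ independently and uniformly. Call $p$ \emph{lost} if $\pi(s_0)$ reduces into $\Omega_p$ and no other $\pi(s_i)$ has the same reduction. By symmetry among the $s_i$, this has probability at most $|\Omega_p|/(R+1)\le c/4$. By Markov's inequality, we can fix $s_1,\dots,s_R$ so that at least half of the $s_0$ lose at most $c|\cP|/2$ primes.

Siegel's lemma gives a nonzero integral polynomial $f$ vanishing at $\pi(s_1),\dots,\pi(s_R)$, of degree $D\ll P^{1-\kappa/k}$ and logarithmic height $O(DB+\log P)=o(P)$. For $s_0$ as above, the numerator of $f(\pi(s_0))$ has absolute value $\exp(o(P))$. It is divisible by at least $c|\cP|/2$ primes of $\cP$, and their product is at least $\exp(c^2P/2)$. So it is zero.
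\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{quant}}\label{s:proof}

Assume that $L$ is not abelian. We may assume that some fibre comes from an abelian variety of dimension at most $g$, since otherwise there is nothing to count. Then $\cL$ has rank $r\le2gn$, and Lemma~\ref{pure} applies.

Fix one of the families $\cA\to Y$ of Lemma~\ref{param}, and let $V$ be its first cohomology. Embed $T=U_0\times Y$ as a closed subscheme of $\bA^M$ by the coordinates $(t,1/Q(t),y)$. Enlarge $N$ so that $\cL$ and $\cA$ extend to the closure $\cT$ of $T$ over $\bZ[1/N]$. Call a point of $\cT(\bF_p)$ \emph{matched} if its Frobenius on $\cL\oplus V$ is matched. Exponents written $O(1)$ depend only on $d,g,n$.

Choose lattices in $\cL$ and $V$. If a matrix is congruent to $1$ modulo $\ell^2$, its eigenvalues generate a torsion-free group. A group of such matrices therefore has connected Zariski closure. So the monodromy groups of all pullbacks of $\cL\oplus V$ have a bounded number of components.

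\begin{lemma}\label{classes}
Let $B$ be large, and let $W\subset T$ be a $\bQ$-irreducible closed subvariety of dimension $k$ and size at most $B$ that dominates $U_0$. There is an integral linear map $\pi\colon\bA^M\to\bA^k$ of size $B^{O(1)}$, finite on $W$, with the following property. For all but $B^{O(1)}$ primes $p$, the $p$-integral points of $W(\bQ)$ with matched reduction map to at most $B^{O(1)}p^{k-\eta}$ classes in $\bF_p^k$.
\end{lemma}

\begin{proof}
We first present $W$ as a cover of affine space. Choose linear forms $u=(u_1,\dots,u_k)$ giving a finite map on $W$, and a linear form $s$ generating $\bQ(W)$ over $\bQ(u)$. These choices need only avoid hypersurfaces of degree $B^{O(1)}$, so the coefficients can be integers bounded by $B^{O(1)}$.

By (S2), the monic minimal polynomials over $\bQ[u]$ of $s$ and of the coordinate functions have size $B^{O(1)}$. Let $F$ be that of $s$, and let $\Delta$ be its discriminant. Let $\Delta_0\in\bZ[u]$ be the primitive squarefree part of $u_1\Delta$. After a change of variables $u_i\mapsto u_i+c_iu_1$ for $i>1$, with $|c_i|\le\deg\Delta_0$, the leading coefficient of $\Delta_0$ in $u_1$ is a constant. Let $\pi$ be given by these new $u_i$. Let $\Delta_1(u_2,\dots,u_k)\ne0$ be the discriminant of $\Delta_0$ in $u_1$.

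Let $N'$ be the product of $N$, that leading coefficient, the denominators of the minimal polynomials, and the numerators of the contents of $\Delta$ and $\Delta_1$. By (S3), $\log|N'|\le B^{O(1)}$. We exclude the primes dividing $N'$.

The ring
\[
\bZ[1/N'][u,1/\Delta_0][s]/(F)
\]
is finite \'etale over $\bZ[1/N'][u,1/\Delta_0]$. It is therefore a normal domain, and so it contains the coordinate functions. Its spectrum $\cW$ thus maps to $\cT$, with generic fibre $W^\circ=W\cap\{\Delta_0\ne0\}$. A $p$-integral point of $W(\bQ)$ at which $\Delta_0$ is a $p$-adic unit gives a $\bZ_{(p)}$-point of $\cW$.

The equation $\Delta_0\Delta_1=0$ accounts for at most $B^{O(1)}p^{k-1}$ classes. If $W^\circ$ has no rational point, we are done. Otherwise $W^\circ$ is geometrically connected, since it is smooth and connected.

Consider the family of curves obtained from $\cW$ over
\[
S=\Spec\bZ[1/N'][u_2,\dots,u_k,1/\Delta_1].
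\]
It satisfies the hypotheses of Lemma~\ref{spec}. By the Zariski--van Kampen theorem, the fundamental group of the punctured line over a point of $S(\bC)$ surjects onto that of $\bC^k\setminus\{\Delta_0=0\}$. Hence every geometric fibre, in any characteristic, is connected and has the same monodromy group as $W^\circ_\bC$.

The identity component of this group is semisimple, as one sees on a fibre over a finite field. It is not linked, by Proposition~\ref{hodge}. By tameness, the fibres have first Betti number $B^{O(1)}$. Proposition~\ref{count} now bounds the number of matched points on each fibre over $S(\bF_p)$ by $B^{O(1)}p^{1-\eta}$. There are at most $p^{k-1}$ such fibres.
\end{proof}

Say that $t\in\bZ^d$ is \emph{split at $p$} if $p\nmid NQ(t)$ and Frobenius at $t\bmod p$ acts trivially on the lattice of $\cL$ modulo $\ell^2$. Let $U_1\to U_0$ be the connected Galois cover trivializing this finite sheaf. Let $\cP(P)$ be the set of primes in $[P,2P]$ that split completely in the field of constants of $U_1$. Then $|\cP(P)|\gg P/\log P$ for large $P$.

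\begin{lemma}\label{split}
There is $c_0>0$ such that, for large $P\le X^{1/3}$, all but $O(X^dP^{-1/2})$ integer points of $[1,X]^d$ are split at no fewer than $c_0|\cP(P)|$ primes of $\cP(P)$.
\end{lemma}

\begin{proof}
Write $\cP=\cP(P)$. Let $1_p$ be the indicator function of being split at $p$, and let $\omega_p$ be its mean on $\bF_p^d$. The Lang--Weil estimate for $U_1$ gives $\omega_p\ge2c_0$ for $p\in\cP$, with $c_0>0$ fixed. The Chinese remainder theorem gives
\[
\sum_t\Bigl(\sum_{p\in\cP}(1_p(t)-\omega_p)\Bigr)^2\ll X^d|\cP|+X^{d-1}P^2|\cP|^2\ll X^d|\cP|.
\]
By Chebyshev's inequality there are $O(X^d/|\cP|)$ exceptions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quant}]
Put $B_0=X^{2\epsilon}$, $P_j=B_j^{C_1}$ and $B_{j+1}=B_j^{C_2}$. Here $C_1$ is large in terms of $d,g,n$, and $C_2$ is large in terms of $C_1$ and $d,g,n$. Choose $\epsilon>0$ so small that $B_{M+1}\le X^{1/3}$, and let $X$ be large.

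Discard the $t$ with $Q(t)=0$ and those whose fibre under $\varphi$ is disconnected. By the quantitative Hilbert irreducibility theorem \cite[\S13]{Ser97}, there are $O(X^{d-1/2}\log X)$ of these. Discard also the exceptions in Lemma~\ref{split} for $P_0,\dots,P_M$. In all we have discarded $O(X^{d-\epsilon})$ points.

Let $t$ be a remaining $(g,X^\epsilon)$-abelian point, with abelian variety $A/K(x)$. Then $\cL_t$ is a summand of $H^1(\Res_{K(x)/\bQ}A)$. Choose a point $y$ as in Lemma~\ref{param}. There are finitely many families, so it suffices to bound the set $S$ of resulting points $z=(t,y)$ that lie in our fixed $T$. These points have distinct $t$-coordinates and logarithmic height at most $B_0$. By Lemma~\ref{param}(ii), the reduction of $z$ is matched whenever $z$ is $p$-integral and $t$ is split at $p$.

Assume that $S$ is nonempty. We construct $\bQ$-irreducible subvarieties $W_0\supsetneq W_1\supsetneq\cdots$ such that $W_j$ has size at most $B_j$ and contains at least $|S|/B_j$ points of $S$. For $W_0$, take a suitable component of $T$.

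Suppose that $W_j$ dominates $U_0$, and let $k$ be its dimension. Apply Lemma~\ref{classes} to obtain $\pi$. If $C_1$ is large, then for each non-excluded $p\in\cP(P_j)$ the classes in that lemma form a set $\Omega_p$ with at most $P_j^{k-\eta/2}$ elements. Put $\Omega_p=\emptyset$ for the excluded primes.

Each $z\in S\cap W_j$ has its $t$-coordinate split at no fewer than $c_0|\cP(P_j)|$ primes. Only $B_j^{O(1)}$ of these are excluded or divide a denominator of $z$. So $\pi(z)$ reduces into $\Omega_p$ for at least $c_0|\cP(P_j)|/2$ primes. The points $\pi(z)$ have logarithmic height $B_j^{O(1)}$. Lemma~\ref{walsh} therefore gives a nonzero polynomial $f$ of size at most $P_j$ such that $f\circ\pi$ vanishes on at least half of $S\cap W_j$.

Since $\pi(W_j)=\bA^k$, the polynomial $f\circ\pi$ does not vanish on $W_j$. By (S1), if $C_2$ is large, some component of $W_j\cap\{f\circ\pi=0\}$ can serve as $W_{j+1}$.

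The dimension drops at each step, so some $W_j$ with $j\le M$ does not dominate $U_0$. Its image lies in a hypersurface of degree at most $B_j$, which contains at most $B_jX^{d-1}$ integer points of $[1,X]^d$. Therefore
\[
|S|\le B_j^2X^{d-1}\le X^{d-1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose any $\varphi$. A point $x$ above an integer point $t\in[1,X]^d$ of $U_0$ has degree at most $n$ and height $O(\log X)$. By (b) and (c), once $X$ is large, every such $t$ is $(g,X^\epsilon)$-abelian. There are $\gg X^d$ of them, so Theorem~\ref{quant} shows that $L$ is abelian.
\end{proof}

\section{Proof of the corollaries}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{corsz}]
Choose $\varphi$, of degree $n$. The group $\pi_1(U_0)$ acts on $\cL$ and on the sheets of $\varphi$ through a compact $\ell$-adic Lie group. Outside a thin set of $t$, the Galois group at $t$ has the same image \cite[\S10.6]{Ser97}. So for all but $o(X^d)$ integer points $t\in[1,X]^d$, there is a single point $x$ above $t$, and $L_x$ has the same image as $L$. In particular $L_x$ is irreducible, so by hypothesis it occurs in $H^1(A)$ for a simple $A/K(x)$.

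By Lemma~\ref{av}(ii), $\dim A$ is at most a constant $g$, and $A$ has good reduction away from $NQ(t)$. The field $K(x)$ is also unramified away from $NQ(t)$. The exponents of primes in $\Delta_{K(x)}$ and in $N_A$ are bounded in terms of $g$ and $n$; for the conductor, see \cite{BK}. Hence $|\Delta_{K(x)}|N_A\ll X^{C}$ for a constant $C$.

Take $\delta=\epsilon(d,g,n)/(2C)$. Then (Sz) makes all these $t$ $(g,X^\epsilon)$-abelian for large $X$, and Theorem~\ref{quant} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cortwo}]
The curve $C$ has a real point at every real place. By Moret-Bailly's theorem \cite{MB}, it has infinitely many totally real closed points. Choose a reduced divisor $D$ of large odd degree supported on such points, using the rational point to adjust the parity. Let $\varphi$ be a function with polar divisor $D$. It is \'etale over $\infty$ with totally real fibre, so its fibre over every large integer $t$ is totally real.

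As in the previous proof, for all but $o(X)$ integers $t\in[1,X]$ this fibre is a single point $x$, and $L_x$ has the same image as $L$. The field $F=K(x)$ is totally real of odd degree. Since the determinant is cyclotomic, $L_x$ is odd, and the image of $G_{F(\zeta_\ell)}$ contains the geometric monodromy. So the residual representation is absolutely irreducible on $G_{F(\zeta_\ell)}$.

We now use a theorem of Snowden \cite[Corollary 1.1.2]{Sno}. For $\ell\ne2,5$, consider a finitely ramified, odd, weight two representation of a totally real field $F$ of odd degree. If its residual representation is irreducible on $G_{F(\zeta_\ell)}$, then it occurs in the Tate module of an abelian variety of $\GL_2$-type.

This applies to $L_x^\vee$, so $L_x$ occurs in $H^1(A)$ for a simple $A/F$. In the notation of Lemma~\ref{av}, a maximal subfield of $\End(A)\otimes\bQ$ has degree $m[Z:\bQ]=\dim A$, so $A$ is of $\GL_2$-type. The proof of Corollary~\ref{corsz} uses only these fibres and applies (Sz) only to these $A$. It therefore shows that $L$ is abelian.
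\end{proof}

\begin{thebibliography}{Del87}
\bibitem[And]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[Bla]{Bla} D. Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in Motives, Proc. Sympos. Pure Math. 55 (1994).
\bibitem[BK]{BK} A. Brumer and K. Kramer, \emph{The conductor of an abelian variety}, Compositio Math. 92 (1994).
\bibitem[Del71]{Del71} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[Del82]{Del82} P. Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900 (1982).
\bibitem[Del87]{Del87} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Progr. Math. 67 (1987).
\bibitem[Del12]{Del12} P. Deligne, \emph{Finitude de l'extension de $\bQ$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie}, Mosc. Math. J. 12 (2012).
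\bibitem[ELV]{ELV} J. Ellenberg, B. Lawrence and A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).
\bibitem[Fal]{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem[Gro]{Gro} A. Grothendieck, \emph{Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. 2 (1966).
\bibitem[Hin]{Hin} M. Hindry, \emph{Why is it difficult to compute the Mordell--Weil group?}, in Diophantine Geometry, Ed. Norm., Pisa (2007).
\bibitem[vK]{vK} R. von K\"anel, \emph{Modularity and integral points on moduli schemes}, arXiv:1310.7263.
\bibitem[KPS]{KPS} T. Krick, L. M. Pardo and M. Sombra, \emph{Sharp estimates for the arithmetic Nullstellensatz}, Duke Math. J. 109 (2001).
\bibitem[KYZ]{KYZ} R. Krishnamoorthy, J. Yang and K. Zuo, \emph{Constructing abelian varieties from rank 2 Galois representations}, arXiv:2208.01999.
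\bibitem[Laf]{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LZ]{LZ} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. 207 (2017).
\bibitem[MB]{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ec. Norm. Sup\'er. 22 (1989).
\bibitem[PVZ]{PVZ} S. Patrikis, J. F. Voloch and Yu. Zarhin, \emph{Anabelian geometry and descent obstructions on moduli spaces}, arXiv:1506.04379.
\bibitem[Pet]{Pet} A. Petrov, \emph{Geometrically irreducible $p$-adic local systems are de Rham up to a twist}, Duke Math. J. 172 (2023).
\bibitem[Sch]{Sch} N. Schappacher, \emph{Periods of Hecke characters}, Lecture Notes in Math. 1301 (1988).
\bibitem[Ser68]{Ser68} J.-P. Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, Benjamin (1968).
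\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg (1997).
\bibitem[SGA1]{SGA} A. Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224 (1971).
\bibitem[Sim]{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Sno]{Sno} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.
\bibitem[ST]{ST} A. Snowden and J. Tsimerman, \emph{Constructing elliptic curves from Galois representations}, Compos. Math. 154 (2018).
\bibitem[Wal]{Wal} M. Walsh, \emph{The algebraicity of ill-distributed sets}, arXiv:1307.0259.
\end{thebibliography}

\end{document}
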